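# Companion constituents on the eigenvariety beyond generic crystalline points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Breuil–Hellmann–Schraen and Wu determined the companion points and companion constituents of a point on the eigenvariety of a definite unitary group under three conditions at $p$: the Galois representation is crystalline, its Frobenius eigenvalues are distinct, and no two of them have ratio $q_v$. We show that any one of the three conditions suffices, under the same Taylor–Wiles hypothesis and for arbitrary integral weights. Outside the de Rham locus, the constituents are governed by characteristic varieties. When the characters of a triangulation are distinct, we also compute the multiplicities of its constituents, without the Taylor–Wiles hypothesis. Wu's conjectures on the socle and on partial classicality follow.

## 1. Introduction

Let $p$ be an odd prime. We study the finite slope part of the completed cohomology of definite unitary groups, at points which need not be generic, de Rham or of regular weight.

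### 1.1. Companion points and main results

We work in the global setting of [W1, §4.2]. Thus we have a definite unitary group in $n$ variables for a CM extension $F/F^+$ split above $p$, a small tame level $U^p$, an absolutely irreducible $\bar\rho$, and the eigenvariety $Y(U^p,\bar\rho)$. The eigenspace $\Pi(\rho)$ in completed cohomology is a representation of $G_p=\prod_{v\mid p}\mathrm{GL}_n(F_v^+)$. The *Taylor–Wiles hypothesis* asks that $F/F^+$ be unramified, $\zeta_p\notin F$, $U^p$ be hyperspecial at inert places, and $\bar\rho(\mathrm{Gal}(\bar F/F(\zeta_p)))$ be adequate. We remove the twist $\iota$ of *loc. cit.* from all characters, so that the eigenvariety maps to the trianguline variety $X_{\rm tri}$.

Let $(\rho,\delta)\in Y(U^p,\bar\rho)$ with $\delta$ locally algebraic, and let $r=(r_v)_{v\mid p}$ be the local components of $\rho$. Write $\mathbf h=(h_{\tau,1}\le\dots\le h_{\tau,n})_\tau$ for the Sen weights of $r$. Let $G=\prod_\tau \mathrm{GL}_n$, with Weyl group $W$, and let $P$ be the standard parabolic subgroup for which $W_P$ is the stabilizer of $\mathbf h$.

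A *triangulation* $\mathcal M_\bullet$ of $r$ is a full flag of $(\varphi,\Gamma)$-submodules in each $D_{\rm rig}(r_v)[1/t]$, over a finite extension of the coefficient field. Its graded pieces are $\mathcal R(\chi_{v,i})[1/t]$ for unique smooth characters $\chi_{v,i}$, which form its *parameter* $\chi$. Parameters of different triangulations are permutations of each other. Consider three conditions.

* **(D)** $\chi_{v,i}\neq\chi_{v,j}$ for all $v$ and $i\ne j$.
* **(U)** $\chi_{v,i}\neq\chi_{v,j}|\cdot|_v$ for all $v,i,j$.
* **(C)** Every $r_v$ is crystalline.

We call $r$ *generic* if both (D) and (U) hold, as in [W1].

Fontaine's module $D_{\rm pdR}(r)$ carries a nilpotent operator $\nu$, the flag induced by $\mathcal M_\bullet$, and the Hodge flag. They define a point $x(\mathcal M_\bullet)$ of the generalized Steinberg variety $Z_P$, up to conjugation. Let $w(\mathcal M_\bullet)\in W/W_P$ be the relative position of the two flags.

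Identify $W/W_P$ with the set $W^P$ of shortest representatives. Let $\sum_{u}a_{w,u}[Z_{B,u}]$ be the characteristic cycle of the simple module of highest weight $ww_0\cdot0$ [BHS3, §2.4], and put
$$\mathrm{Ch}(w)=\bigcup_{u\in W^P,\ a_{w,u}\neq0}Z_{P,u}.$$
Then $Z_{P,w}\subset \mathrm{Ch}(w)\subset\bigcup_{u\le w}Z_{P,u}$. The last set is the locus of relative position $\le w$.

Let $M_w$ be the Verma module of highest weight $w\mathbf h+(0,1,\dots,n-1)$ and $L_w$ its simple quotient. For $M$ in their block, consider the Orlik–Strauch representation
$$\mathcal F(M,\chi)=\mathcal F_{\bar B_p}^{G_p}\big(\mathrm{Hom}(M,L)^{\bar{\mathfrak u}^\infty},\iota(\chi)_{\rm sm}\delta_{B_p}^{-1}\big).$$
We say that it *appears* if it has a non-zero map to $\Pi(\rho)^{\rm an}$. Every point above $\rho$ has the form $(\rho,z^{w\mathbf h}\chi)$ with $\chi$ smooth, and such a point exists exactly when $\mathcal F(M_w,\chi)$ appears. The $\mathcal F(L_w,\chi)$ are the *companion constituents*. They are irreducible under (U).

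**Theorem 1.1.** *Assume the Taylor–Wiles hypothesis. Let $(\rho,\delta)\in Y(U^p,\bar\rho)$ with $\delta$ locally algebraic, and suppose that at least one of (D), (U), (C) holds. Let $\chi$ be a smooth character and $w\in W/W_P$.*

1. *$\mathcal F(L_w,\chi)$ appears if and only if $r$ has a triangulation of parameter $\chi$ with $x(\mathcal M_\bullet)\in\mathrm{Ch}(w)$.*
2. *$(\rho,z^{w\mathbf h}\chi)\in Y(U^p,\bar\rho)$ if and only if $r$ has a triangulation of parameter $\chi$ with $w(\mathcal M_\bullet)\le w$.*

If $r$ is de Rham, then $\nu=0$ and the two conditions coincide [W1, §2.5]. In particular, at every crystalline point the answer is read off from the $\varphi$-stable flags of $D_{\rm cris}$, even when these form a positive-dimensional family.

For a single triangulation we prove more. In §2 we construct an exact functor $\mathbf B_P$ from the block to coherent sheaves supported on $Z_P$. It is a version, for possibly singular blocks, of Bezrukavnikov's functor [Bez].

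**Theorem 1.2.** *Do not assume the Taylor–Wiles hypothesis. Let $(\rho,z^{w'\mathbf h}\chi)\in Y(U^p,\bar\rho)$, where $\chi$ is smooth and satisfies (D). Then $r$ has a unique triangulation $\mathcal M_\bullet$ of parameter $\chi$. Put $x=x(\mathcal M_\bullet)$. There is an integer $m\ge1$ such that, for every $M$ in the block,*
$$\dim\mathrm{Hom}_{G_p}\big(\mathcal F(M,\chi),\Pi(\rho)^{\rm an}\big)=m\cdot\dim\big(\mathbf B_P(M)\otimes k(x)\big).$$
*In particular, $\mathcal F(L_w,\chi)$ appears if and only if $x\in\mathrm{Ch}(w)$.*

**Remark 1.3.** These questions come from conjectures of Breuil [Br] and Hansen [Ha]. When (D), (U) and (C) all hold, Theorem 1.1 is due to Breuil–Hellmann–Schraen for regular weights [BHS3]. For arbitrary weights it is due to Wu, in [W1] for the given refinement and in [W2] for all refinements. Ding found companion points of non-classical points for $n=2$ [Di]. In regular weight, Breuil–Ding treated generic potentially crystalline points [BD], He treated certain Steinberg points [He], and Qian described local companion points under regularity conditions [Q]. Theorem 1.2 is in line with the expectations of [EGH, §6.2]. Hellmann–Hernandez–Schraen proved such a formula for $n=3$, at regular generic crystalline points and under the Taylor–Wiles hypothesis [HHS].

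**Remark 1.4.** One would like Theorem 1.1 with no condition on the point. We do not treat non-integral weights, nor points at which (D), (U) and (C) all fail.

### 1.2. Existence of companion constituents

Automorphic forms give an exact functor on the deformed category $\mathcal O$. We show that it is determined by its behaviour at the generic points of the root hyperplanes in weight space. There it suffices to know that $\nu$ is semisimple on a certain quotient of a Verma module. For a simple root this is a schematic form of the partial de Rham property of Ding and Wu. A slope argument reduces the other roots to simple ones. This proves Theorem 1.2. Reduction to codimension one is a standard device in deformed category $\mathcal O$ [So1, Fi]. Here we combine it with an induction on Plücker coordinates.

For Theorem 1.1 we use a proper space of triangulations, as in [EGH, §5.3], and find equations for it at all points with integral weights. We pass between triangulations by deforming to classical points, following the strategy of [W2].

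### 1.3. Outline of the paper

Section 2 constructs $\mathbf B_P$, and §3 characterizes it. Section 4 concerns the space of triangulations. Theorem 1.2 is proved in §5 and Theorem 1.1 in §6.

### 1.4. Notation

The coefficient field $L$ is enlarged when needed. We take from [W1, §2] the varieties
$$X_P=\tilde{\mathfrak g}\times_{\mathfrak g}\tilde{\mathfrak g}_P=G\times^BY_P,\qquad Y_P\subset\mathfrak b\times G/P,$$
and their components $X_{P,w}$, $Y_{P,w}$. We omit $P$ when $P=B$. The scheme $X_P$ is a local complete intersection, flat over $\mathfrak t$, and $Z_P$ is its reduced fibre over $0$. A point of $Z_P$ of relative position $w_x$ lies on $X_{P,w}$ exactly when $w\ge w_x$, and it is a smooth point of $X_{P,w_x}$.

Let $S=L[a_{\tau,i}]$ be the coordinate ring of $\mathfrak t\simeq\mathfrak t^*$, let $A$ be its completion at $0$, and put $C_P=A\otimes_{S^W}S^{W_P}$. "Torsion" refers to $S$ or $A$, and "rationally" means over their fraction field. Rationally, $C_P$ is a product of fields indexed by $W/W_P$, and the $w$-th factor corresponds to $X_{P,w}$.

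## 2. Category $\mathcal O$ and sheaves on the local models

### 2.1. The deformed category

Let $\tilde{\mathcal O}_P$ be the block of the deformed category $\mathcal O$ over $A$ containing the Verma modules $\Delta_w$ of highest weight $w\mathbf h+(0,\dots,n-1)+a$. Write $\nabla_w$ for their duals. The objects killed by $\mathfrak m_A$ form the ordinary block $\mathcal O_P$. For another standard parabolic $Q$, define $\tilde{\mathcal O}_Q$ using any increasing weight with stabilizer $W_Q$. We use the following standard facts [So1, So2, Fi].

**(O1)** $\tilde{\mathcal O}_P$ is the category of finite modules over a finite free $A$-algebra. It is a highest weight category for the Bruhat order, with standard objects $\Delta_w$ and costandard objects $\nabla_w$. It has finite global dimension and is rationally semisimple.

**(O2)** The projective cover $\Xi_P$ of $L_e$ is tilting, and each $\Delta_w$ occurs once in its Verma flag. It surjects onto each $\nabla_w$. Each projective embeds in a sum of copies of $\Xi_P$ with $A$-flat cokernel. The ring $C_P$ acts on the block, through its $w$-th factor on $\Delta_w$, and $\mathrm{End}(\Xi_P)=C_P$. Put $\mathbb V=\mathrm{Hom}(\Xi_P,-)$.

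**(O3)** For $P\subset Q$, the exact translation functors satisfy
$$T^{\rm on}\nabla_w=\nabla_w,\qquad T^{\rm out}\Xi_Q=\Xi_P,\qquad T^{\rm on}\Xi_P=C_P\otimes_{C_Q}\Xi_Q.$$
For $P=B$ and $w\in W^Q$, we have $T^{\rm on}L_w=L_w$.

**(O4)** For $P=B$, the wall-crossing functors satisfy $\mathbb V\theta_s=\mathbb V(-)\otimes_{S^s}S$. The adjunction maps $\mathrm{id}\to\theta_s\to\mathrm{id}$ can be normalized to correspond to $1\mapsto\alpha_s\otimes1+1\otimes\alpha_s$ and to multiplication. For $ws>w$ they give exact sequences
$$0\to\nabla_w\to\theta_s\nabla_w\to\nabla_{ws}\to0,\qquad 0\to\Delta_{ws}\to\theta_s\Delta_w\to\Delta_w\to0.$$
The tilting modules are the sums of summands of the modules $\theta_{s_k}\cdots\theta_{s_1}\Delta_e$. Their bounded homotopy category is $D^b(\tilde{\mathcal O}_B)$.

An exact $A$-linear functor sends $A$-flat objects to $A$-flat objects, since it commutes with tensoring by finite $A$-modules.

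**Lemma 2.1.** *Let $F,F'$ be exact $A$-linear functors from $\tilde{\mathcal O}_P$ to quasi-coherent sheaves on an $A$-scheme. Every $C_P$-linear map $F(\Xi_P)\to F'(\Xi_P)$ extends uniquely to a natural transformation.*

*Proof.* Rationally $F(M)=\mathbb VM\otimes_{C_P}F(\Xi_P)$, so there is a unique rational extension. If $M$ is projective, embed it in $\Xi_P^k$ as in (O2). Then $F(M)$ is the intersection of its rational span with $F(\Xi_P)^k$, and likewise for $F'$. So the extension maps $F(M)$ to $F'(M)$. Projective presentations give the general case. ∎

### 2.2. The functor

We base change the varieties from $S$ to $A$ without changing notation.

**Proposition 2.2.** *There is an exact $A$-linear functor $\mathbf B_P:\tilde{\mathcal O}_P\to\mathrm{Coh}(X_P)$ with $\mathbf B_P(\Xi_P)=\mathcal O_{X_P}$, compatibly with $C_P$. The sheaf $\mathbf B_P(\nabla_w)$ is $\mathcal O_{X_{P,w}}$ and is Cohen–Macaulay. The support of $\mathbf B_P(L_w)$ is $\mathrm{Ch}(w)$.*

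*Proof.* **Step 1: convolution.** The map $q:\tilde{\mathfrak g}\to\tilde{\mathfrak g}_P$ is proper, between smooth varieties of equal dimension with trivial canonical bundles, and $Rq_*\mathcal O=\mathcal O\otimes_{S^{W_P}}S$. The map $\pi_P:X\to X_P$ is a Tor-independent base change of $q$. Hence $R\pi_{P*}\mathcal O=\mathcal O\otimes_{S^{W_P}}S$, and $R\pi_{P*}$ commutes with $R\mathcal Hom(-,\mathcal O)$. The functor $\Theta_P=L\pi_P^*R\pi_{P*}$ is convolution with the structure sheaf of $\tilde{\mathfrak g}\times_{\tilde{\mathfrak g}_P}\tilde{\mathfrak g}$.

For a simple reflection $s$ this scheme is $X_e\cup X_s$, and there are exact sequences
$$0\to\mathcal O_{X_e}\to\mathcal O_{X_e\cup X_s}\to\mathcal O_{X_s}\to0,\qquad 0\to\omega_{X_s}\to\mathcal O_{X_e\cup X_s}\to\mathcal O_{X_e}\to0.\tag{2.1}$$
The first map is multiplication by $\alpha_s\otimes1+1\otimes\alpha_s$. Bezrukavnikov–Riche [BR, Thm. 2.2.1 and the remark after it] prove that $X_w$ is Cohen–Macaulay. They also prove that, along a reduced word for $w$, the sheaves $\mathcal O_{X_s}$ convolve to $\mathcal O_{X_w}$ and the sheaves $\omega_{X_s}$ convolve to $\omega_{X_w}$.

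**Step 2: Soergel bimodules.** For a Soergel bimodule $E$, let $\mathcal K(E)$ be $\mathcal O_X\otimes_{S\otimes S}E$ modulo torsion. We claim that for $E=S\otimes_{S^{s_1}}\cdots\otimes_{S^{s_k}}S$,
$$\mathcal K(E)=\mathcal G:=\Theta_{s_k}\cdots\Theta_{s_1}\mathcal O_{X_e}.$$
Convolution with $\mathcal O_{X_s}$ does not change $R\pi_{s*}$, because $X_s\subset\tilde{\mathfrak g}\times_{\tilde{\mathfrak g}_s}\tilde{\mathfrak g}$ is smooth and birational to $\tilde{\mathfrak g}$. So, for $ws>w$, both $\Theta_s\mathcal O_{X_w}$ and $\Theta_s\mathcal O_{X_{ws}}$ are extensions of $\mathcal O_{X_{ws}}$ by $\mathcal O_{X_w}$. For the same reason $R\pi_{G*}\mathcal O_{X_w}=\mathcal O_{\tilde{\mathfrak g}}$.

Thus $\mathcal G$ is a sheaf filtered by the $\mathcal O_{X_w}$. It is torsion-free and generated by $\pi_{G*}\mathcal G$, which equals $\mathcal O_{\tilde{\mathfrak g}}\otimes_SE$ by the projection formula. The resulting surjection $\mathcal O_X\otimes_{S\otimes S}E\to\mathcal G$ is rationally bijective, which proves the claim.

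It follows that $\Theta_s\mathcal K(E)=\mathcal K(E\otimes_{S^s}S)$. This is natural in $E$ and matches the maps of (2.1) with those of (O4), since both assertions can be checked rationally.

**Step 3: the regular block.** Define $\mathbf B:D^b(\tilde{\mathcal O}_B)\to D^b\mathrm{Coh}(X)$ by applying $\mathcal K\circ\mathbb V$ to complexes of tilting modules. Then $\mathbf B(\Xi_B)=\mathcal O_X$ and $\mathbf B\theta_s\simeq\Theta_s\mathbf B$. By (O4), (2.1) and induction on length,
$$\mathbf B(\nabla_w)=\mathcal O_{X_w},\qquad\mathbf B(\Delta_w)=\omega_{X_w}.$$
Projectives therefore go to sheaves, and all objects go to complexes in degrees $[-c,0]$ for some minimal $c\ge0$.

By (O1), every object $M$ embeds in an object $J\otimes_AN$, where $J$ has a $\nabla$-flag and $N$ is a finite $A$-module (coinduce from $A$). Since $\mathcal O_{X_w}$ is $A$-flat, $\mathbf B(J\otimes_AN)$ is a sheaf. Now $H^{-c}\mathbf B(M)$ injects into $H^{-c}\mathbf B(J\otimes_AN)$, so $c=0$ and $\mathbf B$ is exact.

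**Step 4: singular blocks.** The bimodule $S\otimes_{S^{W_P}}S$ is a summand of a bimodule $E$ as in Step 2 [So3]. Its image under $\mathcal K$ is the structure sheaf of $\tilde{\mathfrak g}\times_{\tilde{\mathfrak g}_P}\tilde{\mathfrak g}$, since that scheme is a local complete intersection, flat over $\mathfrak t$. So $\Theta_P\mathbf B(M)$ is a summand of some $\mathbf B(\theta_{s_k}\cdots\theta_{s_1}M)$, and is a sheaf. As $\pi_P$ is surjective, $L\pi_P^*$ preserves the top non-zero cohomological degree. Hence $R\pi_{P*}\mathbf B(M)$ is a sheaf.

The exact functor $\pi_{P*}\mathbf BT^{\rm out}$ sends $\Xi_P$ to the free module $\mathcal O_{X_P}\otimes_{C_P}C_B$. By Lemma 2.1 it has a summand $\mathbf B_P$ with $\mathbf B_P(\Xi_P)=\mathcal O_{X_P}$. The same lemma and (O3) give $\mathbf B_PT^{\rm on}\simeq\pi_{P*}\mathbf B$.

The sheaf $\mathbf B_P(\nabla_w)$ is the torsion-free quotient of $\mathcal O_{X_P}$ belonging to $w$, so it is $\mathcal O_{X_{P,w}}$. It also equals $R\pi_{P*}\mathcal O_{X_w}$, whose derived dual $R\pi_{P*}\mathbf B(\Delta_w)$ is a sheaf. So it is Cohen–Macaulay.

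**Step 5: supports.** Every $M\in\mathcal O_P$ has a finite coresolution by modules with dual Verma flags. Hence $\mathbf B_P(M)$ is zero or Cohen–Macaulay of dimension $\dim Z_P$, and its support is that of its cycle. For $P=B$, the cycle of $\mathcal O_{X_w}/\mathfrak m_A$ is the characteristic cycle of the Verma module [BHS3, Prop. 2.4.6]. By additivity, $\mathbf B(L_w)$ has cycle $\sum_ua_{w,u}[Z_{B,u}]$. Finally, $\pi_{P*}[Z_{B,u}]$ is $[Z_{P,u}]$ for $u\in W^P$ and is zero otherwise [W1, §2.5]. ∎

## 3. Rigidity

In this section we characterize $\mathbf B_P$ by a condition in codimension one. Fix $x\in Z_P(L)$ of relative position $w_x$. Let $\mathcal O_x$ be the completed local ring of $X_P$ at $x$, and $\mathbf B_x$ the completed stalk of $\mathbf B_P$. For each $\tau$, choose a basis $e_1,\dots,e_n$ over $\mathcal O_x$ adapted to the first flag. Then $\nu$ is upper triangular with diagonal $a$. We call the second flag the Hodge flag.

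### 3.1. The walls

Let $\alpha$ be the root given by $\tau$ and $i<j$. We drop $\tau$ from the notation and put $\mathfrak p=(a_i-a_j)\subset A$. After localizing at $\mathfrak p$, a unitriangular change of basis gives
$$\nu e_l'=a_le_l'\quad(l\ne j),\qquad\nu e_j'=a_je_j'+be_i'.$$
A $\nu$-stable flag decomposes along the plane $V_\alpha=\langle e_i',e_j'\rangle$ and the remaining lines. So $(X_P)_{\mathfrak p}$ is a disjoint union of pieces indexed by the orbits of $s_\alpha$ on $W/W_P$.

Consider an orbit $w'<w$ with two elements. On its piece, the Hodge flag is determined by a stable line in $V_\alpha$, locally spanned by $c'e_i'+ce_j'$. The piece is the hypersurface
$$c\big((a_i-a_j)c'+bc\big)=0\tag{3.1}$$
in a $\mathbb P^1$-bundle, and $X_{P,w'}$ is given by $c=0$. Let $\vartheta$ be the eigenvalue on the line, and put $u=\vartheta-a_i$ and $u'=\vartheta-a_j$. Then $uc'=bc$ and $u'c=0$. The corresponding factor of $(C_P)_{\mathfrak p}$ is $A_{\mathfrak p}[u]/(uu')$, with $u=0$ on the branch $w'$ and $u'=0$ on the branch $w$.

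The Shapovalov element [Hu, §4.12] gives a map $\Delta_{w'}/\mathfrak p\to\Delta_w/\mathfrak p$ which is injective on every fibre. Its cokernel $\Delta_{w,\alpha}$ is flat over $A/\mathfrak p$.

**Theorem 3.1.** *Let $\mathbf M$ be an exact $A$-linear functor from $\tilde{\mathcal O}_P$ to finite modules over a complete Noetherian local $\mathcal O_x$-algebra with residue field $L$. Put $\mathcal N=\mathbf M(\Xi_P)$. Suppose that:*

1. *the two actions of $C_P$ on $\mathcal N$ agree;*
2. *$b$ kills $\mathbf M(\Delta_{w,\alpha})_{\mathfrak p}$ for all $\alpha$ and $w$ with $s_\alpha w<w$.*

*Then there is a natural isomorphism $\mathbf B_x(M)\otimes_{\mathcal O_x}\mathcal N\simeq\mathbf M(M)$.*

We keep these assumptions for the rest of §3.

**Lemma 3.2.** *Let $N$ be the summand of $\mathcal N_{\mathfrak p}$, or of $(\mathcal O_x)_{\mathfrak p}$, on the piece $\{w',w\}$. Then $N[u']=cN$.*

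*Proof.* This is clear where $c$ is a unit, so assume $c'=1$. For the structure sheaf it follows from (3.1).

For $\mathcal N$, let $\Xi'$ be the corresponding summand of $(\Xi_P)_{\mathfrak p}$. It is an extension of $(\Delta_{w'})_{\mathfrak p}$ by $\Xi'[u']=(\Delta_w)_{\mathfrak p}$. On the latter, $u$ acts as $a_j-a_i$. So $u$ induces a map $\Delta_{w'}\to\Delta_w$ over the residue field of $\mathfrak p$. This map is non-zero, since $u$ is not divisible by $a_i-a_j$ in $\mathrm{End}(\Xi')$. A non-zero map between Verma modules over a field is unique up to scalars. Hence $\Xi'[u']/u\Xi'=(\Delta_{w,\alpha})_{\mathfrak p}$.

Assumption (2) now gives $bN[u']\subset uN=bcN$. For $f\in N[u']$, write $bf=bcg$. Then $f-cg$ is killed by $u'$ and by $u=bc$, hence by $a_i-a_j$. As $N$ is torsion-free, $f=cg$. ∎

### 3.2. Plücker coordinates

For a torsion-free $C_P$-module $N$ and $\Omega\subset W/W_P$, let $N_\Omega$ be the image of $N$ in its rational summand indexed by $\Omega$. We use the same notation for torsion-free objects of $\tilde{\mathcal O}_P$.

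Let $P\subset Q'\subset Q$, where $Q'$ is obtained from $Q$ by remembering one more step $\mathrm{Fil}_d$ of the Hodge flag, of rank $d$ and in one factor $\tau$. Let $T$ be the translation from $\tilde{\mathcal O}_{Q'}$ to $\tilde{\mathcal O}_P$. For $v\in W/W_{Q'}$, put $[v]=vW_{Q'}/W_P$. By (O2) and (O3),
$$\mathbf M(T\nabla_v)=\mathcal N_{[v]},\qquad\mathbf M(T\Delta_v)=\ker(\mathcal N_{\le v}\to\mathcal N_{<v}).\tag{3.2}$$
Here $\le v$ and $<v$ denote preimages in $W/W_P$. Projection embeds the second module in the first. The same statements hold for $\mathbf B_x$.

Put $I=v\{1,\dots,d\}$. Let $p_v\in\mathcal O_x$ be the coefficient of $\bigwedge_{l\in I}e_l$ in a fixed generator of $\bigwedge^d\mathrm{Fil}_d$.

**Lemma 3.3.** *If $vW_Q=w_xW_Q$, multiplication by $p_v$ maps $\mathbf M(T\nabla_v)$ isomorphically onto $\mathbf M(T\Delta_v)$. The same holds for $\mathbf B_x$.*

*Proof.* Where the eigenvalues of $\nu$ are distinct, $\nu$ has a unitriangular eigenbasis. There $p_v$ is a unit on each component indexed by $[v]$, and the two modules agree. Both modules are $A$-flat, so each is the intersection of its localizations at height one primes. It remains to compare them at $\mathfrak p=(a_i-a_j)$, one piece at a time.

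By (3.2), they agree unless the piece is $\{w'<w\}$ with $w\in[v]$ and $w'\notin[v]$. In that case Lemma 3.2 says that $\mathbf M(T\Delta_v)$ is $c$ times $\mathbf M(T\nabla_v)$.

By unitriangularity, $p_v$ is a unit on the components in $[v]$ unless $\alpha$ lies in the factor $\tau$, $j\in I$ and $i\notin I$. In that case $p_v$ is a unit times $c$, and the piece has $w\in[v]$ and $w'\notin[v]$, as required.

Finally, suppose $w\in[v]$ and $w'\notin[v]$, but $\mathrm{Fil}_d$ does not separate $i$ from $j$. Then $w'W_Q<w_xW_Q$, so $x\notin X_{P,w'}$. Thus $c$ is a unit on this piece, as is $p_v$. ∎

*Proof of Theorem 3.1.* By Lemma 2.1, each element of $\mathcal N$ defines a transformation $\mathbf B_x\to\mathbf M$. This gives a natural map $\mathbf B_x(M)\otimes\mathcal N\to\mathbf M(M)$. Choose a free resolution $F_\bullet$ of $\mathcal N$ over $\mathcal O_x$. Let $H_k(M)$ be the homology of
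$$\cdots\to\mathbf B_x(M)\otimes F_1\to\mathbf B_x(M)\otimes F_0\to\mathbf M(M)\to0,\tag{3.3}$$
with $\mathbf M(M)$ in degree $-1$. The complex is exact as a functor of $M$, and $H_\bullet(\Xi_P)=0$.

We show, by descending through the parabolics $Q$, that $H_\bullet((\Xi_P)_\Omega)=0$ for $\Omega=w_xW_Q/W_P$. This holds for $Q=G$. Assume it for $Q$, and let $Q'$ be as above. Let $\mathcal C\subset\tilde{\mathcal O}_{Q'}$ be the Serre subcategory of objects whose simple subquotients $L_v$ satisfy $vW_Q\le w_xW_Q$. Its objects are filtered by quotients of the corresponding $\Delta_v$.

Suppose that $H_{k-1}\circ T$ vanishes on $\mathcal C$, as it does for $k=-1$. Then $H_k\circ T$ is right exact on $\mathcal C$. To show that it vanishes, it suffices to treat these $\Delta_v$.

* If $vW_Q<w_xW_Q$, no component indexed by $[v]$ passes through $x$. So $\mathbf B_x(T\Delta_v)$ and $\mathbf M(T\Delta_v)$ are rationally zero. Being torsion-free, they vanish.
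* If $vW_Q=w_xW_Q$, Lemma 3.3 identifies the complexes (3.3) for $T\Delta_v$ and $T\nabla_v$. The surjection $(\Xi_P)_\Omega\to T\nabla_v$ has kernel $TM'$ with $M'\in\mathcal C$. So $H_k(T\nabla_v)$ injects into $H_{k-1}(TM')=0$.

Thus $H_\bullet\circ T$ vanishes on $\mathcal C$, which proves the assertion for $Q'$.

For $Q=P$ we obtain $H_\bullet(\nabla_{w_x})=0$. Since $\mathbf B_x(\nabla_{w_x})$ is a regular quotient ring of $\mathcal O_x$, it follows that $\mathrm{Tor}^{\mathcal O_x}_k(L,\mathcal N)=0$ for large $k$. Apply the local criterion of flatness to a high syzygy of $\mathcal N$ over a power series ring over $\mathcal O_x$. It shows that $\mathcal N$ has finite flat dimension over $\mathcal O_x$.

For any $w$, the module $\mathbf B_x(\nabla_w)$ is zero or maximal Cohen–Macaulay over the Gorenstein ring $\mathcal O_x$. It therefore has an infinite coresolution by finite free modules. So its higher Tor groups with $\mathcal N$ vanish, and $\mathbf B_x(\nabla_w)\otimes\mathcal N$ embeds in a power of $\mathcal N$. The map from this torsion-free module to $\mathbf M(\nabla_w)$ is surjective and rationally bijective, hence bijective. Thus $H_\bullet(\nabla_w)=0$ for all $w$. These objects generate $D^b(\tilde{\mathcal O}_P)$, so $H_\bullet=0$. ∎

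## 4. Local models for the space of triangulations

The constructions of this section are products over $v\mid p$. We write them for one local field $K$, with set of embeddings $\Sigma$. Let $\mathfrak X$ be the generic fibre of the framed deformation space, and $\mathcal T$ the space of characters of $(K^\times)^n$. Recall that $X_{\rm tri}$ has a dense open subset $U_{\rm tri}$, smooth over $\mathcal T$, whose completions are the trianguline deformation spaces. Its dimension is $n^2+\dim B$ [BHS1, §2.2].

### 4.1. Representability

Let $\mathfrak T$ classify pairs $(r,\delta)\in\mathfrak X\times\mathcal T$ together with fibrewise non-zero morphisms
$$\ell_j:\mathcal R(\delta_1\cdots\delta_j)\to\textstyle\bigwedge^jD_{\rm rig}(r)\qquad(1\le j\le n),$$
taken up to scalars and satisfying the Plücker relations of the flag variety. The cohomology of a family of $(\varphi,\Gamma)$-modules is a perfect complex in degrees $[0,2]$, compatible with base change [KPX, §4.4]. So each $\ell_j$ is a point of the projectivization of a coherent sheaf. The Plücker relations are closed conditions, and $\mathfrak T$ is proper over $\mathfrak X\times\mathcal T$.

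At a point, $\ell_j$ is a split injection times a monomial in the $t_\tau$ [KPX, Cor. 6.2.9]. Call the point *saturated* if these monomials are trivial. This is an open condition, since it says that the $\ell_j$ are non-zero on each $\tau$-Sen module.

The image of $\mathfrak T$ is closed and contains $U_{\rm tri}$, hence $X_{\rm tri}$. It is stable under multiplying $\delta$ by algebraic characters with non-negative exponents. Fix $\mathbf h$ and an integer $k\ge\max h_{\tau,i}$. Near a point $(r,z^{w\mathbf h}\chi)$, we regard $X_{\rm tri}$ as a subset of the image of $\mathfrak T$ by twisting by $z^{k-w\mathbf h}$.

**Lemma 4.1.** *Let $r$ have weights $\mathbf h$ and let $\chi$ be smooth. The points of $\mathfrak T$ above $(r,z^k\chi)$ are the triangulations of parameter $\chi$. The completion at such a point represents the deformations of $(r,\mathcal M_\bullet)$. Under (D), the map $\mathfrak T\to\mathfrak X\times\mathcal T$ is a closed immersion near $(r,z^k\chi)$.*

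*Proof.* Over an Artinian local ring, the $\ell_j$ become split injective after inverting $t$, so they define a triangulation. For the converse we use the following observation.

(∗) If no Sen weight of $E(\eta^{-1})$ is a positive integer, every morphism $\mathcal R(\eta)\to E[1/t]$ lands in $E$. This remains true for Artinian deformations of $E$ and $\eta$.

Indeed, $t^{-a}E(\eta^{-1})/t^{1-a}E(\eta^{-1})$ has no invariants for $a\ge1$. By the choice of $k$, (∗) applies to the exterior powers of a triangulation.

Under (D), there are no morphisms between different graded pieces. So a triangulation of given parameter is unique, also after extending scalars to an Artinian ring. The fibre is thus empty or a reduced point, and properness gives the last claim. ∎

### 4.2. The equations

**Proposition 4.2.** *Let $(r,\mathcal M_\bullet)$ have weights $\mathbf h$ and parameter $\chi$. There are non-zero constants $c_{\psi,\tau}$ with the following property. Let $Y_{P,\chi}$ be the scheme of tuples $(\nu,\mathrm{Fil},\phi,N)$ such that:*

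* *$(\nu,\mathrm{Fil})\in Y_P$, and $\phi,N$ are upper triangular $n\times n$ matrices;*
* *$\phi_{lj}=0$ unless $\chi_l=\chi_j$, and $N_{lj}=0$ unless $\chi_l=\chi_j|\cdot|$;*
* *whenever $\chi_l=\chi_j|\cdot|$,*
$$[\phi,N]_{lj}=\sum_\tau c_{\chi_j,\tau}\,\nu_{\tau,lj}.\tag{4.1}$$

*Then the completion of $\mathfrak T$ at $(r,\mathcal M_\bullet)$ and that of $Y_{P,\chi}$ at some point have a common formally smooth cover. Its relative dimensions over them are the dimension of the space of matrices $\phi$, and $n^2$, respectively. On this cover:*

1. *$(\nu,\mathrm{Fil})$ is the datum on $D_{\rm pdR}$.*
2. *The entries $\phi_{ll},\nu_{\tau,ll}$ are coordinates on the deformation space of $\chi_l$, and $\nu_{\tau,ll}$ is the $\tau$-weight. In weight zero the deformation is $\chi_l\,\mathrm{unr}(1+\phi_{ll})$.*
3. *A deformation is potentially crystalline exactly when $\nu=N=0$.*

*Proof.* Let $\Psi=\{\chi_1,\dots,\chi_n\}$, and write $\psi^\pm=\psi|\cdot|^{\pm1}$. Let $\mathcal C$ be the category of successive extensions of the $\mathcal R(\psi)[1/t]$ with $\psi\in\Psi$. It is an abelian length category whose simple objects have endomorphism ring $L$.

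**Cohomology.** For smooth $\eta$, the formulas in [KPX, Prop. 6.2.8] give $H^2(\mathcal R(\eta)[1/t])=0$. They also show that $H^1(\mathcal R(\eta)[1/t])=H^1(\mathcal R(\eta))$ has dimension $|\Sigma|+1$ if $\eta=1$, and $|\Sigma|$ otherwise. For large $a$ there is an exact sequence
$$H^1(\mathcal R(\eta)[1/t])\xrightarrow{(\nu_\tau)}H^1\big(t^{-a}\mathcal R(\eta)/t^a\mathcal R(\eta)\big)=L^\Sigma\to H^2(t^a\mathcal R(\eta))\to0,$$
as in the proof of [BHS3, Lem. 3.4.2]. For $\eta=|\cdot|$, the last space is a line. Each coordinate line of $L^\Sigma$ maps onto it, because $H^2(t_\tau^{-2a}t^a\mathcal R(\eta))=0$. So in this case the functionals $\nu_\tau$ satisfy one linear relation, with all coefficients non-zero.

**A presentation.** Since $\mathrm{Ext}^1$ is right exact, $\mathcal C$ is the category of finite-dimensional modules over the completed path algebra $\Lambda$ of its Ext-quiver. Each functor $D_{{\rm pdR},\tau}$ is exact and one-dimensional on simple objects, so it is isomorphic to the forgetful functor. Fontaine's operator thus becomes an element $\nu_\tau$ of the radical of $\Lambda$, which we are free to conjugate.

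The modules over $\Lambda/(\nu)$ are the de Rham objects of $\mathcal C$. By [Be2], these are equivalent to Weil–Deligne representations with constituents in $\Psi$. Such a representation is a space $\bigoplus V_\psi$, on which the Weil group acts by $\psi\cdot\mathrm{unr}(1+\phi)$ with $\phi$ nilpotent, together with maps $N:V_\psi\to V_{\psi^+}$ commuting with $\phi$. Lift the components of $\phi$ and $N$ to $\Lambda$.

Let $\tilde\Lambda$ be the completed path algebra with arrows all components of $\phi$, $N$ and the $\nu_\tau$. It surjects onto $\Lambda$, say with kernel $\mathfrak j$. By the dimension formulas, there is exactly one superfluous arrow for each pair $\psi,\psi^+\in\Psi$. Hence $\mathfrak j$ is topologically generated by any choice of elements of $e_{\psi^+}\mathfrak je_\psi$ with non-zero linear parts, one for each pair.

Choose $R_\psi\in e_{\psi^+}\mathfrak je_\psi$ congruent to $e_{\psi^+}[\phi,N]e_\psi$ modulo $(\nu)$. If its linear part vanished, it would lie in $\mathfrak j\cdot\mathrm{rad}+\mathrm{rad}\cdot\mathfrak j$. Its image modulo $(\nu)$ would then lie in $\mathrm{rad}^3$, which is false. Give $\phi,N$ degree $1$ and the $\nu_\tau$ degree $2$. We have shown that
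$$R_\psi=e_{\psi^+}\Big([\phi,N]-\sum_\tau c_{\psi,\tau}\nu_\tau\Big)e_\psi+(\text{paths of degree}\ge3\text{ lying in }(\nu)),$$
with all $c_{\psi,\tau}\ne0$.

**Removing the higher terms.** Take an unwanted path $yu$ of least degree, with last arrow $y$. According as $y$ is a component of $\nu_\tau$, $\phi$ or $N$, make the substitution
$$\nu_\tau\mapsto(1+\lambda u)^{-1}\nu_\tau(1+\lambda u),\qquad N\mapsto N+\lambda u,\qquad\text{or}\qquad\phi\mapsto\phi+\lambda u.$$
For a suitable scalar $\lambda$ this removes $yu$. In the same degree, it creates only a multiple of $uy^-$, possibly in another relation. Here $y^-$ is the arrow $y$ with both endpoints twisted by $|\cdot|^{-1}$, and the term is absent if an endpoint leaves $\Psi$.

After as many steps as the path has arrows, the whole path has been twisted by $|\cdot|^{-1}$. Since $\Psi$ is finite, the term eventually disappears. We proceed degree by degree. The substitutions converge, and they preserve $\phi$ and $N$ modulo $(\nu)$. So we may assume that the $R_\psi$ have no higher terms.

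**Conclusion.** A deformation of $\mathcal M_\bullet$ is now a deformation of a $\Lambda$-module with a composition series. In an adapted basis of vectors homogeneous for the idempotents, it is given by matrices satisfying (4.1). A deformation of $D_{\rm rig}(r)$ is obtained by adding a $\nu$-stable Hodge flag ([Be1], [BHS3, Prop. 3.5.1], [W1, §3.3]). Choosing both an adapted basis and a framing of $r$ gives the cover. Properties (1)–(3) hold by construction. ∎

### 4.3. Irreducible components

**Lemma 4.3.** *Let $X'$ be an irreducible component of $X_{\rm tri}$ through $(r,z^{w\mathbf h}\chi)$.*

1. *After twisting, $X'$ is the image of an irreducible component $\mathcal Y$ of $\mathfrak T$. At any point $(r,\mathcal M_\bullet)\in\mathcal Y$ above the given point, each formal branch of $\mathcal Y$ dominates the completion of $\mathcal T$ and maps into $X_{P,w}$. In particular, $w(\mathcal M_\bullet)\le w$.*
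2. *If (D) holds and $w=w(\mathcal M_\bullet)$, then $X_{\rm tri}$ is irreducible at the given point.*

*Proof.* (1) Choose a point of $X'\cap U_{\rm tri}$ at which, for each $\tau$, distinct subsets of the weights of equal size have sums that are distinct modulo $\mathbb Z$. By (∗) and the uniqueness of the triangulation, $\mathfrak T$ and the twist of $X'$ coincide near this point. Let $\mathcal Y$ be the component through it. By properness its image is the twist of $X'$.

The differentials of local coordinates on $\mathcal T$ are generically independent on $\mathcal Y$, hence on each formal branch. This gives dominance. Comparing the two factorizations of the Sen polynomial, as in the proof of [W1, Prop. 3.5], shows that $C_P$ acts on the branch through its $w$-th factor. As the branch is torsion-free, it maps into $X_{P,w}$.

(2) Under (D), $\phi$ is diagonal. Equations (4.1) read $f_e(\nu)=u_eN_e$, where $e=(l,j)$ runs over the pairs with $l<j$ and $\chi_l=\chi_j|\cdot|$, and $u_e=\phi_{ll}-\phi_{jj}$. These pairs form a forest, so the $u_e$ are linearly independent. No $f_e$ vanishes identically on $Y_{P,w}$, which surjects onto $\mathfrak b$.

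The preimage of $Y_{P,w}$ in $Y_{P,\chi}$ is therefore flat over $Y_{P,w}$, with reduced complete intersection fibres and smooth generic fibre. As $Y_{P,w}$ is smooth at our point, this preimage is normal by Serre's criterion. It corresponds to an irreducible formal subscheme of $\mathfrak T$ of dimension $n^2+\dim B$. By (1) and Lemma 4.1, that subscheme contains the completion of $X_{\rm tri}$, so they are equal. ∎

Let $\mathfrak T_{\mathbf h}\subset\mathfrak T$ be the reduced subspace of pairs $(r,\mathcal M_\bullet)$ as in Lemma 4.1 which satisfy (U). It is proper over the product of $\mathfrak X$ and the space of smooth characters satisfying (U).

**Lemma 4.4.** *The space $\mathfrak T_{\mathbf h}$ has pure dimension $\dim X_{\rm tri}-\dim\mathfrak t$. Two irreducible components that meet have a common point with generic parameter. For a closed $G$-stable $Z\subset Z_P$, the locus $x(\mathcal M_\bullet)\in Z$ is Zariski closed, and points with generic parameter are dense in it.*

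*Proof.* In constant integral weight, $D_{\rm pdR}$ is a vector bundle with an operator $\nu$ [W1, Appendix A]. The $\ell_j$ give its first flag. The Hodge steps are subbundles, being generalized eigenspaces for the Lie algebra of $\Gamma$ on finite truncations of $D_{\rm dif}$. This proves closedness.

Under (U), there is no $N$ and no equation (4.1). The local model of $\mathfrak T_{\mathbf h}$ is thus the product of the nilpotent locus of $Y_P$ and the affine space of matrices $\phi$. The non-generic locus is a union of hyperplanes $\phi_{ll}=\phi_{jj}$ in the second factor. All remaining assertions follow. ∎

## 5. Companion constituents of a fixed triangulation

### 5.1. The automorphic functor

We treat two cases together. In the first, $\Pi=\widehat S(U^p,L)_{\mathfrak m^S}$ and $R=R_{\bar\rho,S}$. In the second, the Taylor–Wiles hypothesis holds, $R=R_\infty$, and $\Pi=\Pi_\infty[\mathfrak a]$ for a maximal ideal $\mathfrak a$ of $S_\infty[1/p]$. We use the following properties ([BHS1, §3], [BHS3, §5.1], [W1, proof of Prop. 5.12]).

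* **(P1)** $\Pi$ is unitary. Its restriction to a small compact open subgroup $H$ is a finite sum of copies of $C(H,L)$.
* **(P2)** Let $\mathcal S$ be the coherent sheaf dual to $J_{B_p}(\Pi^{\rm an})$. Its schematic support $\mathcal E$ maps to $X_{\rm tri}$. Locally on $\mathcal E$, the sheaf $\mathcal S$ is finite projective over weight space.
* **(P3)** For an algebraic representation $V$, the ring $R[1/p]$ acts on $\mathrm{Hom}_H(V,\Pi)$ through an Artinian quotient over which $r$ is de Rham.

For a point $y$ of $\mathrm{Spf}(R)^{\rm rig}$ and a smooth character $\chi$, put
$$\mathbf M_{y,\chi}(M)=\varprojlim_k\Big(\mathrm{Hom}_{\mathfrak g}(M/\mathfrak m_A^k,\Pi^{\rm an})^{U_0}[\mathfrak m_y^\infty][\mathfrak m_\chi^\infty]\Big)'.$$
Here $U_0$ and the Hecke action are as in [W1, §4.4], and $\mathfrak m_\chi$ is the ideal of the character $\iota(\chi)_{\rm sm}$. Under (P1), this functor is exact with values in finite $A$-modules [HHS, Thm. 3.14, Prop. 3.17, proof of Prop. 6.5].

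Write $M(\mu)$, $L(\mu)$ and $\Delta(\mu)$ for the Verma, simple and deformed Verma modules attached to $\mu+(0,\dots,n-1)$. Then $\mathbf M_{y,\chi}(\Delta(\mu))$ is the completed stalk of $\mathcal S$ at $(y,z^\mu\chi)$. For $M\in\mathcal O_P$, the adjunction formula [BHS3, Lem. 5.2.1] gives
$$\mathrm{Hom}_{G_p}\big(\mathcal F(M,\chi),\Pi[\mathfrak m_y]^{\rm an}\big)=\big(\mathbf M_{y,\chi}(M)/(\mathfrak m_y,\mathfrak m_\chi)\big)'.\tag{5.1}$$

### 5.2. Fontaine's operator along a wall

Fix a root $\alpha=(\tau,i<j)$ and an integer $m\ge1$. Consider a family $r$ of local representations, with functions $\sigma_1,\dots,\sigma_n$ on the base such that $\sigma_i=\sigma_j+m$. The module $D^+_{{\rm dif},\tau}(r)/t^{m+1}$, taken at a large finite cyclotomic level, is finite projective over the base. It carries the operator $\partial$ given by the Lie algebra of $\Gamma$, with $\partial t=t$. Let $I(\sigma)$ be the ideal generated by the matrix coefficients of
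$$\Phi=\prod_{\substack{1\le l\le n,\ 0\le e\le m\\(l,e)\ne(j,m)}}(\partial-\sigma_l-e).$$
This ideal commutes with base change. It is unchanged if $\sigma$ is permuted together with the indices $i,j$. It vanishes on an Artinian de Rham family of $\tau$-weights $\sigma$, because $\partial$ is then semisimple with eigenvalues among the $\sigma_l+e$.

**Proposition 5.1.** *Let $\mu$ be integral with $\mu_{\tau,i}-\mu_{\tau,j}=m$. Let $\Delta(\mu)_\alpha$ be the Shapovalov cokernel of §3.1. Then $I(\mu_\tau+a_\tau)$ kills $\mathbf M_{y,\chi}(\Delta(\mu)_\alpha)$.*

*Proof.* Consider the wall $\mathrm{wt}_\tau\delta_i-\mathrm{wt}_\tau\delta_j=m$. The Shapovalov element defines a map between the universal Verma modules over this wall. It therefore induces a Hecke-equivariant map between the corresponding subspaces of $J_{B_p}(\Pi^{\rm an})$, up to the twist $z^{-m\alpha}$. The cokernel of the dual map is a coherent quotient $\mathcal Q$ of $\mathcal S$. Its completed stalk at any point $(y',z^{\mu'}\chi')$ of integral weight on the wall is $\mathbf M_{y',\chi'}(\Delta(\mu')_\alpha)$. By exactness, these stalks are flat over the wall.

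We may thus choose an affinoid neighbourhood $U$ of $(y,z^\mu\chi)$ such that $\mathcal Q(U)$ is finite free over a polydisc in the wall. It suffices to show that $I$ kills its fibres at a Zariski dense set of weights. At an integral weight $\mu'$, the fibre is a sum, over points of $U$, of modules
$$\mathbf M_{y',\chi'}\big(M(\mu')/M(s_\alpha\mu')\big).\tag{5.2}$$

Let $g=\mathrm{diag}(p,\dots,p,1,\dots,1)$ at one place. The function $|\delta(g)|$ is bounded above on $\mathcal E$, since $\Pi$ is unitary, and it is bounded below on $U$. If $L(\mu'')$ is a constituent of $M(\mu')$, all partial sums of each $\mu'_{\tau'}-\mu''_{\tau'}$ are non-negative. If also $\mathbf M_{y',\chi'}(L(\mu''))\ne0$, then $(y',z^{\mu''}\chi')\in\mathcal E$, and the two bounds bound these partial sums. So there is a constant $\kappa\ge m$, depending only on $U$, such that all entries of $\mu'-\mu''$ have absolute value at most $\kappa$.

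Take those $\mu'$ for which, after deleting the entry $(\tau,j)$, every row is decreasing with gaps greater than $2\kappa$. They are Zariski dense in the polydisc. For them, the only possible $\mu''$ are $\mu'$ and $s_\alpha\mu'$. These two weights are adjacent in the Bruhat order, so $L(s_\alpha\mu')$ occurs once in $M(\mu')$. Hence (5.2) equals $\mathbf M_{y',\chi'}(L(\mu'))$.

If $\alpha$ is simple, $L(\mu')$ is finite-dimensional. Then $I$ kills this module by (P3), and the proposition holds for simple roots.

In general, let $\mu^+$ be the decreasing rearrangement of $\mu'$. It moves the entry $(\tau,j)$ to position $i+1$. Put $\beta=(\tau,i<i+1)$. The module $L(\mu')$ is a constituent of $M(\mu^+)$. It is not a constituent of $M(s_\beta\mu^+)$, as one sees by summing the first $i$ entries in the row $\tau$. By exactness, $\mathbf M_{y',\chi'}(L(\mu'))$ is a subquotient of $\mathbf M_{y',\chi'}(M(\mu^+)/M(s_\beta\mu^+))$. The simple case shows that the latter is killed by $I(\mu^+_\tau)=I(\mu'_\tau)$. ∎

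### 5.3. The multiplicity formula

**Theorem 5.2.** *Let $(y,z^{w'\mathbf h}\chi)\in\mathcal E$ with $\chi$ satisfying (D). Let $x$ be the point attached to the unique triangulation of parameter $\chi$. Then $\mathcal N=\mathbf M_{y,\chi}(\Xi_P)$ is a non-zero $\mathcal O_x$-module, and*
$$\mathbf M_{y,\chi}(M)\simeq\mathbf B_x(M)\otimes_{\mathcal O_x}\mathcal N\qquad(M\in\tilde{\mathcal O}_P).$$

*Proof.* Write $\mathbf M=\mathbf M_{y,\chi}$. The module $\mathcal N$ is $A$-free and is rationally the sum of the $\mathbf M(\Delta_w)$, so it is non-zero. Let $\mathbb T$ be the image of $\widehat R_y\widehat\otimes\widehat{\mathcal O}_{\mathcal T,\chi}$ in $\mathrm{End}(\mathcal N)$. By Lemma 2.1, $\mathbf M$ takes values in $\mathbb T$-modules.

Since $X_{\rm tri}$ is reduced, (P2) and Lemma 4.1 show that the ideal of $\mathfrak T$ kills every $\mathbf M(\Delta_w)$. It therefore kills $\mathcal N$, and the triangulation deforms over $\mathbb T$. A basis of $D_{\rm pdR}$ gives an $A$-algebra map $\mathcal O_x\to\mathbb T$. Both actions of $C_P$ on $\mathbf M(\Delta_w)$ are through the $w$-th factor, by (O2) and Lemma 4.3(1). This proves assumption (1) of Theorem 3.1.

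For assumption (2), put $\mu=w\mathbf h$, $e=\mu_{\tau,i}$ and $m=e-\mu_{\tau,j}$. Up to cyclotomic extension of scalars, the generalized $e$-eigenspace of $\partial$ on $D^+_{{\rm dif},\tau}/t^{m+1}$ is
$$t^e\big(\mathrm{Fil}^{-e}D_{{\rm pdR},\tau}/\mathrm{Fil}^{-e+m+1}D_{{\rm pdR},\tau}\big),$$
and $\partial$ acts on it as $e+\nu$ [W1, §A.2]. Localize at $\mathfrak p=(a_i-a_j)$, restrict to the piece containing $w$, and reduce modulo $\mathfrak p$. The plane $V_\alpha$ has Hodge weights $e$ and $e-m$, so it is a direct summand of this eigenspace. On $V_\alpha$, the factor $(i,0)$ of $\Phi$ is $\nu-a_i$, and all other factors are invertible. Thus $b$ lies in the localization of $I(\mu_\tau+a_\tau)$. Proposition 5.1 gives assumption (2), and Theorem 3.1 applies. ∎

Theorem 1.2 follows from (5.1) and Proposition 2.2, with $m=\dim\mathcal N/(\mathfrak m_y,\mathfrak m_\chi)\mathcal N$.

**Corollary 5.3.** *The socle conjecture and the partial classicality conjecture of [W1, §5.7] are true.*

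*Proof.* The first asserts that, at a generic point of integral weight on the patched eigenvariety, $\mathcal F(L_w,\chi)$ appears whenever $x\in Z_{P,w}$. This follows from Theorem 5.2, since $Z_{P,w}\subset\mathrm{Ch}(w)$. It implies the second by [W1, Prop. 5.21]. ∎

## 6. Applications to all companion points

We now assume the Taylor–Wiles hypothesis and prove Theorem 1.1. The representation $\rho$ gives a point $(r,\zeta)$ of $\mathfrak X\times(\mathfrak X_{\bar\rho^p}\times\mathbb U^g)$, and $\Pi(\rho)$ is the corresponding eigenspace of $\Pi_\infty$ [W1, proof of Thm. 4.12]. Let $X^\zeta$ be the set of $(r',\delta')$ such that $(r',\delta',\zeta)$ lies on the patched eigenvariety. It is a union of irreducible components of $X_{\rm tri}$ [BHS1, Thm. 3.21].

Let $E_w$ be the set of triples $(r',\chi',\zeta')$ at which $\mathcal F(L_w,\chi')$ appears in $\Pi_\infty$. It is the support of a coherent sheaf [W1, §4.4] whose completed stalks are finite projective over those of $S_\infty[1/p]$ [HHS, Prop. 3.17]. Thus $E_w$ is Zariski closed, of pure dimension
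$$\dim X_{\rm tri}-\dim\mathfrak t+\dim(\mathfrak X_{\bar\rho^p}\times\mathbb U^g).\tag{6.1}$$

By exactness, $\mathcal F(M_w,\chi)$ appears if and only if some $\mathcal F(L_u,\chi)$ with $u\le w$ does. So part (2) of the theorem follows from part (1). By Lemma 4.3(1), it suffices to consider parameters $\chi$ of triangulations.

### 6.1. Distinct characters

Under (D), call $(r,\mathcal M_\bullet)$ *automorphic* if $(r,z^{w\mathbf h}\chi)\in X^\zeta$ for some $w$. By Theorem 5.2 this then holds for all $w\ge w(\mathcal M_\bullet)$, and Theorem 1.1(1) holds for $\chi$. The following proposition therefore settles case (D).

**Proposition 6.1.** *Under (D), if one triangulation of $r$ is automorphic, then all are.*

*Proof.* Any two composition series are joined by a chain in which consecutive series differ in one step. So let $\mathcal M_\bullet$ be automorphic, and let $\mathcal M'_\bullet$ differ from it only in step $i$ at one place $v$. Let $F,F'$ be their flags and $w,w'$ their relative positions.

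For each $\tau$, choose a basis of $D_{{\rm pdR},\tau}$ adapted to $F$ and to the Hodge flag. Let $J$ be the set of $\tau$ at $v$ for which the Hodge flag induces on $F_{i+1}/F_{i-1}$ a line different from those of $F_i$ and $F_i'$. For $\tau\in J$ we have $(w\mathbf h)_{\tau,i}>(w\mathbf h)_{\tau,i+1}$. For $\tau\notin J$ we may choose the basis adapted to $F'$ as well. Let $a'$ be a variable operator, diagonal in these bases, with $a'_{\tau,i}=a'_{\tau,i+1}$ for $\tau\in J$. It preserves all three flags.

We construct a deformation over $L[[s,a']]$, using the equations $f_e(\nu)=u_eN_e$ of Lemma 4.3. Denote values at the base point by a superscript $0$. Then $\phi^0=0$, so $f_e(\nu^0)=0$. Keep the flags fixed and put $\nu=\nu^0+sa'$. For $e\ne(i,i+1)$, put
$$(u_e,N_e)=\begin{cases}\big(sf_e(a')/N_e^0,\ N_e^0\big)&\text{if }N_e^0\ne0,\\ \big(s,\ f_e(a')\big)&\text{if }N_e^0=0.\end{cases}$$
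The entries of $\nu$ and $N$ between $i$ and $i+1$ are zero. If $\chi_i/\chi_{i+1}=|\cdot|^{\pm1}$, also put $\phi_{ii}-\phi_{i+1,i+1}=s$. These conditions on $\phi$ can be solved, because the pairs involved form a forest.

Both triangulations deform, with constant relative positions. They give saturated formal points of $\mathfrak T$ with the same Galois representation, and with parameters
$$\delta=z^{w\mathbf h}\tilde\chi,\qquad\delta'=z^{w'\mathbf h}s_i\tilde\chi,\qquad\mathrm{wt}(\tilde\chi)=sa'.$$
By Artin approximation [Ar], there is an analytic family of such pairs over a small polydisc $\mathbb D$ in $(s,a')$. It satisfies the same relations and agrees with the formal family to first order. We may assume that it is saturated everywhere.

Consider the points of $\mathbb D$ where $\mathrm{wt}(\delta)$ is integral and strictly decreasing, with very large gaps apart from those fixed by $J$. They are Zariski dense. Since each $|\delta_l(p)|$ is constant on $\mathbb D$, a pair of characters with a large gap satisfies both genericity conditions. The only other pair is $(i,i+1)$, when $J$ contains all embeddings at $v$. Its ratio has constant weight, and it is either generic at the centre or non-constant by construction. So these points contain a Zariski dense set $\mathbb D_1$ on which $\delta$ is generic.

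Both $(r,\delta)$ and $(r,\delta')$ map $\mathbb D_1$ into $U_{\rm tri}$, hence map $\mathbb D$ into $X_{\rm tri}$. By Lemma 4.3(2), the first map lands in $X^\zeta$.

At a point of $\mathbb D_1$, the weights are regular and the first triangulation has relative position $w_0$. By Theorem 5.2, the locally algebraic constituent $\mathcal F(L_{w_0},\chi_1)$ appears, where $\chi_1$ is the parameter at that point. Its smooth factor is an irreducible principal series, so $\mathcal F(L_{w_0},\chi_1)\simeq\mathcal F(L_{w_0},s_i\chi_1)$. Hence the second triangulation is automorphic too. The second map thus sends $\mathbb D_1$, and so all of $\mathbb D$, into $X^\zeta$. At the centre this says that $\mathcal M'_\bullet$ is automorphic. ∎

### 6.2. Repeated characters

*Proof of Theorem 1.1 under (U).* Let $\mathfrak T^\zeta_{\mathbf h}\subset\mathfrak T_{\mathbf h}$ be the closed subset where $(r',z^{w_0\mathbf h}\chi')\in X^\zeta$. At a point of it with generic parameter, the completion of $X_{\rm tri}$ is irreducible and is the part of $\mathfrak T$ above $X_{P,w_0}$ [W1, Cor. 3.7, Thm. 3.8]. Since $Z_P\subset X_{P,w_0}$, the set $\mathfrak T^\zeta_{\mathbf h}$ contains every irreducible component of $\mathfrak T_{\mathbf h}$ through that point. By Lemma 4.4 it then contains the whole connected component. Call such connected components, and their points, automorphic. For generic parameters this agrees with §6.1.

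*Some triangulation of $r$ is automorphic.* Take an irreducible component, through the given point, of the fibre of $X^\zeta$ over its weight. It has dimension at least $\dim\mathfrak T_{\mathbf h}$. Over the locus (U) it lies in the proper image of $\mathfrak T_{\mathbf h}$, so it is the image of an irreducible component of $\mathfrak T_{\mathbf h}$. That component contains points with generic parameter, and they are automorphic.

*Every triangulation of $r$ is automorphic.* Take two triangulations differing in one step. In Proposition 4.2, choose a homogeneous basis adapted to both. Add a variable diagonal matrix to $\phi$ and keep everything else fixed. This deforms both triangulations. So their connected component in $\mathfrak T_{\mathbf h}\times_{\mathfrak X}\mathfrak T_{\mathbf h}$ contains two triangulations of one generic representation. By Proposition 6.1, those two are automorphic together, and hence so are the original two.

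Now suppose $x(\mathcal M_\bullet)\in\mathrm{Ch}(w)$. By Lemma 4.4, $(r,\mathcal M_\bullet)$ lies in the closure of the automorphic points with generic parameter satisfying the same condition. These map into $E_w$ by Theorem 5.2. As $E_w$ is closed, $(r,\chi,\zeta)\in E_w$.

Conversely, suppose $(r,\chi,\zeta)\in E_w$. By (6.1), an irreducible component of $E_w$ through this point is, over the locus (U), the image of an irreducible component of $\mathfrak T_{\mathbf h}\times\mathfrak X_{\bar\rho^p}\times\mathbb U^g$. On the latter, Theorem 5.2 gives $x\in\mathrm{Ch}(w)$ at all points with generic parameter. By Lemma 4.4 this holds everywhere on it, in particular at some triangulation of $r$ of parameter $\chi$. ∎

### 6.3. Arbitrary crystalline points

*Proof of Theorem 1.1 under (C).* If $\mathcal F(L_w,\chi)$ appears, then $(r,z^{w\mathbf h}\chi)\in X_{\rm tri}$. Lemma 4.3(1) gives a triangulation with $w(\mathcal M_\bullet)\le w$. As $\nu=0$, we get $x(\mathcal M_\bullet)\in\mathrm{Ch}(w)$.

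For the converse, let $\mathfrak C$ be the connected component containing $r$ of Kisin's crystalline deformation space of weights $\mathbf h$. It is smooth, hence irreducible. After trivializing $D_{\rm cris}$, it is smooth over the space of pairs $(\varphi,\mathrm{Fil})$ ([Ki]; [W1, proof of Thm. 4.1]).

We first find an automorphic generic representation in $\mathfrak C$. Apply Lemma 4.3(1) to a component of $X^\zeta$ through the given point. We get a component $\mathcal Y$ of $\mathfrak T$ and a point of $\mathcal Y$ above $r$. A formal branch of $\mathcal Y$ there corresponds to a minimal prime $\mathfrak q$ of the completed local ring of the model in Proposition 4.2.

The equations of the model are linear in $(\nu,N)$, and $\nu=N=0$ at our point. So scaling $(\nu,N)$ acts on the completed local ring. A subgroup of finite index in $L^\times$ fixes $\mathfrak q$, and hence $\mathfrak q$ contains the degree zero part of each of its elements. The function
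$$\mathfrak d=\prod_v\prod_{l<j}(\phi_{v,ll}-\phi_{v,jj})$$
has degree zero. It does not lie in $\mathfrak q$, because the branch dominates the completion of $\mathcal T$. Therefore no power of $\mathfrak d$ lies in $\mathfrak q+(\nu,N)$. By Proposition 4.2(2) and (3), the crystalline locus of $\mathcal Y$ has a component through our point which contains points with generic parameter. These lie over $\mathfrak C$ and are automorphic.

Consider the set of $r'\in\mathfrak C$ such that $(r',z^{w_0\mathbf h}\chi')\in X^\zeta$ for some ordering $\chi'$ of the Frobenius eigenvalues. It is Zariski closed, being the image of a closed set under a finite map. By the first paragraph of §6.2, it contains a neighbourhood of the generic representation just found. It is therefore all of $\mathfrak C$. By Proposition 6.1, every triangulation of every generic $r'\in\mathfrak C$ is automorphic.

Finally, let $\mathcal M_\bullet$ be a triangulation of $r$ of parameter $\chi$ with $x(\mathcal M_\bullet)\in\mathrm{Ch}(w)$. It corresponds to a $\varphi$-stable flag of $D_{\rm cris}(r)$. Keep this flag and the Hodge flag fixed, and move $\varphi$ to nearby generic operators preserving the first flag. By smoothness, we obtain generic pairs $(r',\mathcal M'_\bullet)$ over $\mathfrak C$, with the same point $x$, such that $(r',\chi')$ tends to $(r,\chi)$. Theorem 5.2 gives $(r',\chi',\zeta)\in E_w$. Since $E_w$ is closed, $\mathcal F(L_w,\chi)$ appears in $\Pi(\rho)$. ∎
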